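\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}[1]{{\mathcal #1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\weakly}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{First order Mean Field Games without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that time dependent first order Mean Field Game systems with a local coupling have weak solutions even when the coupling is not monotone. The result holds in every dimension, for every time horizon and for large data. It covers all continuous couplings with the usual coercive power growth. For $C^2$ Hamiltonians with positive definite Hessian, it also covers all continuous couplings that are unbounded below, such as the aggregating powers. We show moreover that monotonicity is necessary for uniqueness and for Sobolev regularity. If the coupling decreases anywhere, then suitable constant data admit uncountably many bounded equilibria, whose densities have no Sobolev regularity of any positive order. The proofs combine convex integration with convex duality.
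\end{abstract}

\maketitle

\section{Introduction}

Mean Field Games (MFG) were introduced by J.-M. Lasry and P.-L. Lions \cite{LasLio} and by M. Huang, R. Malham\'e and P. Caines \cite{HuaMalCai}, to describe Nash equilibria of differential games with a continuum of identical players.

In the deterministic model considered here, the players move on the flat torus $\T^d$ during a time interval $[0,T]$. Each of them anticipates the density $m(t,x)$ of the population and chooses a path $\gamma$ so as to minimize
\begin{equation}\label{eq:cost}
\int_0^T L(\gamma(t),\gamma'(t))+f\big(\gamma(t),m(t,\gamma(t))\big)\dd t+\phi_T(\gamma(T)).
\end{equation}
The coupling $f$ is \emph{local}: it depends on the density only through its value at the position of the player. The game is in equilibrium when the optimal paths, started from the initial density $m_0$, reproduce $m$. If $L(x,v)=\sup_\xi\{-v\cdot\xi-H(x,\xi)\}$, this leads to the system
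\begin{equation}\label{eq:mfg}
\left\{
\begin{array}{ll}
-\partial_t\phi+H(x,\nabla\phi)=f(x,m) & \text{in }(0,T)\times\T^d,\\[3pt]
\partial_tm-\nabla\cdot\big(mD_\xi H(x,\nabla\phi)\big)=0 & \text{in }(0,T)\times\T^d,\\[3pt]
m(0,\cdot)=m_0,\quad \phi(T,\cdot)=\phi_T & \text{in }\T^d.
\end{array}\right.
\end{equation}

In most of MFG theory, existence and uniqueness rest on separate grounds. Existence comes from compactness and a fixed point theorem, and monotonicity of $f$ in the density is needed only for uniqueness. This is the case for smoothing nonlocal couplings \cite{LasLio}, and for local couplings in the presence of a nondegenerate diffusion \cite{Por}. In the latter setting even aggregating couplings $f=-m^\beta$ can be treated, under restrictions on $\beta$ or on the data \cite{CirTon,CirGhi}.

System \eqref{eq:mfg} is an exception. Nothing in it prevents the density from oscillating, and $f(x,m)$ does not pass to weak limits. Its existence theory has therefore been built on monotonicity. Weak solutions were obtained by convex duality in \cite{Car,CarGra,CarGraPorTon}, by elliptic regularization in \cite{Mun}, and recently by Minty's method in \cite{GomUce}.

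The regularity theory relies on the same assumption. P.~J. Graber and A.~R. M\'esz\'aros \cite{GraMes}, following \cite{ProSan}, proved that if $f$ is strongly monotone and grows like $m^{q-1}$, then $m^{q/2}\in L^2(0,T;H^1(\T^d))$ for regular data. The finer results of \cite{Mun,CarMunPor} use the ellipticity in space-time that monotonicity provides. Thus the known estimates that give compactness for the density are themselves consequences of monotonicity. Two basic questions arise. Does any regularity survive without monotonicity? If not, do equilibria exist at all?

These questions concern natural models, such as $f=(m-m_*)^2$, where the players prefer an intermediate density, or $f=-m^\beta$. For stationary problems in one dimension, D. Gomes, L. Nurbekyan and M. Prazeres \cite{GomNurPra} found explicit solutions with decreasing couplings, and observed that they can be discontinuous and non-unique. We are not aware of any general existence theorem in the time dependent case. Where $f$ decreases, \eqref{eq:mfg} is the hyperbolic system of compressible potential flow, with conditions at both ends of the time interval, and classical solutions need not exist (Remark \ref{rem:noclassical}).

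We answer both questions for the standard notion of weak solution, that of \cite{CarGra,GraMes}. As a preparatory result we prove the following.

\begin{theorem}[Theorems \ref{thm:focusing} and \ref{thm:necessity}]\label{thm:intro1}
Let $H$ be of class $C^2$ with $D^2_{\xi\xi}H$ positive definite, let $f$ be continuous, and let $T>0$. Assume one of the following.
\begin{itemize}
\item[(i)] $\inf_{m\ge0}f(x,m)=-\infty$ for every $x$, the density $m_0$ is continuous and positive, and $\phi_T\in C^2(\T^d)$.
\item[(ii)] $H$ and $f$ do not depend on $x$, the function $f$ fails to be nondecreasing, $\phi_T=0$, and $m_0$ is a suitable positive constant.
\end{itemize}
Then \eqref{eq:mfg} has uncountably many weak solutions with $\phi$ Lipschitz and $m$ bounded. Their densities have no Sobolev regularity in space, of any positive order, on any open set.
\end{theorem}

Case (i) includes $f=-m^\beta$ for every $\beta>0$. Case (ii) shows that the Sobolev estimate of \cite{GraMes} and the Lasry--Lions uniqueness theorem both fail as soon as monotonicity does, however short the horizon.

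Our main result removes monotonicity from the existence theorem of \cite{CarGra}, for couplings that are finite at $m=0$. It also gives criteria for uniqueness and non-uniqueness in terms of the nondecreasing envelopes
\begin{equation}\label{eq:envelopes}
f^-(x,m):=\min_{s\ge m}f(x,s),\qquad f^+(x,m):=\max_{0\le s\le m}f(x,s).
\end{equation}

\begin{theorem}[Theorems \ref{thm:main} and \ref{thm:alternative}]\label{thm:intro2}
Let $H$ be convex in $\xi$ and grow like $|\xi|^r$. Let $f$ be continuous on $\T^d\times[0,\infty)$ and grow like $m^{q-1}$. Here $r,q>1$ are arbitrary, and the precise assumptions are (H1)--(H4) below.
\begin{itemize}
\item[(i)] System \eqref{eq:mfg} has a weak solution.
\end{itemize}
Moreover, let $(\bar\phi,\bar m)$ be a weak solution for the nondecreasing coupling $\frac12(f^-+f^+)$.
\begin{itemize}
\item[(ii)] If $f^-(x,\bar m)=f^+(x,\bar m)$ a.e., then $(\bar\phi,\bar m)$ solves \eqref{eq:mfg}, and all weak solutions have the same running cost $f(\cdot,m)$.
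\item[(iii)] If $\bar m>0$ and $f^-(x,\bar m)<f^+(x,\bar m)$ on a set of positive measure, then \eqref{eq:mfg} has infinitely many weak solutions with distinct densities.
\end{itemize}
\end{theorem}

Let us describe the idea. Suppose that a density $m$ is the optimal response of the population to a prescribed running cost $h(t,x)$. We look for such a pair with $h=f(x,m)$. If we add to $m$ a fast oscillation that travels with the players, the total cost barely changes, so the new density is still almost optimal for the same $h$. When $f^-(x,m)<h<f^+(x,m)$, the value $m$ lies between two densities that are compatible with the cost $h$, and the oscillation can move it towards them.

This places the problem within convex integration \cite{DacMar,MulSve}. We use the argument based on points of continuity of Baire-one maps, due to B. Kirchheim \cite{Kir}; see also \cite{DeLSze}. The strategy of solving a monotone modification of the equation and then adding oscillations comes from the work of K. H\"ollig \cite{Hol}, K. Zhang \cite{Zha}, and S. Kim and B. Yan \cite{KimYan} on forward-backward diffusion. It requires a classical background solution, and once the relevant open set of states has been found it gives Theorem \ref{thm:intro1}.

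No such background is available for Theorem \ref{thm:intro2}. There the density is only known to be in $L^q$ and may vanish, and the value function is only in $BV$. The main new point is to remove the error after each oscillation by solving a \emph{monotone} game. Its coupling depends measurably on $(t,x)$ and is chosen to pass through the oscillating state. The Lasry--Lions inequality then shows that this correction does not undo the oscillation. As a result, no regularity theory is needed at any stage.

We do not treat couplings that are bounded below but not coercive. Nor do we address which equilibria, if any, are selected by a vanishing noise.

Section \ref{sec:prelim} contains the assumptions, a variational characterization of weak solutions and the basic oscillations. Theorem \ref{thm:intro1} is proved in Section \ref{sec:warmup}, and Theorem \ref{thm:intro2} in Section \ref{sec:main}. These two sections are independent of each other.

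\section{Preliminary results on duality and oscillations}\label{sec:prelim}

We write $Q=(0,T)\times\T^d$, $y=(t,x)$ and $D=(\partial_t,\nabla)$. The symbols $\iint$ and $\int$ denote integrals over $Q$ and $\T^d$, unless another domain is indicated.

\medskip
\noindent{\bf Standing assumptions.}
\begin{enumerate}
\item[(H1)] (Hamiltonian) $H:\T^d\times\R^d\to\R$ is continuous, it is convex and differentiable in $\xi$, and $D_\xi H$ is continuous.
\item[(H2)] (Coupling) $f:\T^d\times[0,\infty)\to\R$ is continuous.
\item[(H3)] (Data) $m_0\in C(\T^d)$ is positive and $\phi_T$ is Lipschitz. We do not normalize the mass of $m_0$.
\end{enumerate}
In Subsection \ref{sub:pairs} and in Section \ref{sec:main} we also assume the following.
\begin{enumerate}
\item[(H4)] (Growth) There are $r,q>1$ and $C>0$ such that
\[
\tfrac1C|\xi|^r-C\le H(x,\xi)\le C|\xi|^r+C,\qquad \tfrac1Cm^{q-1}-C\le f(x,m)\le Cm^{q-1}+C .
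\]
\end{enumerate}
The conjugate exponents of $r$ and $q$ are denoted by $r'$ and $p$.

\subsection{Weak solutions}
We use the notion of solution from \cite{CarGra,GraMes}.

\begin{definition}\label{def:weak}
Let $(\phi,m)\in BV(Q)\times L^q(Q)$ with $m\ge0$ and $\nabla\phi\in L^r(Q)$, and put $v=-D_\xi H(x,\nabla\phi)$. The pair $(\phi,m)$ is a \emph{weak solution} of \eqref{eq:mfg} if the following hold.
\begin{itemize}
\item[(i)] The functions $mf(x,m)$, $mv$ and $mL(x,v)$ are integrable.
\item[(ii)] $\partial_tm+\nabla\cdot(mv)=0$ and $m(0)=m_0$ in the sense of distributions.
\item[(iii)] $-\partial_t\phi+H(x,\nabla\phi)\le f(x,m)$ in the sense of distributions, $\phi(T)\le\phi_T$ in the sense of traces, and
\begin{equation}\label{eq:energy}
\int\phi(0)m_0=\iint m\big(L(x,v)+f(x,m)\big)+\int\phi_T\dd m(T).
\end{equation}
\end{itemize}
Here $m(T)$ is the final value of the narrowly continuous representative of $m$. A weak solution is called \emph{bounded} if $(\phi,m)\in W^{1,\infty}(Q)\times L^\infty(Q)$. This notion does not involve $q$ and $r$, and we use it also when (H4) is not assumed.
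\end{definition}

The Hamilton--Jacobi equation is thus relaxed to an inequality where there are no players. Accordingly, the densities and costs compatible with equilibrium form the closed set
\[
\s Z:=\{(x,m,h):\ m\ge0,\ h=f(x,m)\}\cup\{(x,0,h):\ h\le f(x,0)\}.
\]

\begin{remark}
The interpretation of weak solutions as Nash equilibria does not use monotonicity. We recall the argument, in the spirit of \cite{AmbFig,San}, for a bounded solution. Let $\hat f=\limsup_{\e\to0}\rho_\e*f(\cdot,m)$, where $\rho_\e$ is a standard mollifier, and use this representative in \eqref{eq:cost}. By Jensen's inequality, $\rho_\e*\phi$ is a classical subsolution with right-hand side $\rho_\e*f(\cdot,m)+o(1)$. By Fatou's lemma, every path $\gamma$ therefore costs at least $\phi(0,\gamma(0))$. On the other hand, by the superposition principle, $m$ is the flow of marginals of a measure on integral curves of $v$. By \eqref{eq:energy}, almost all of these curves cost exactly $\phi(0,\gamma(0))$. Hence almost every player is optimal against all deviations.
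\end{remark}

\subsection{Optimal responses to a given cost}\label{sub:pairs}
Assume (H1)--(H4). For $m\ge0$ and $w\in\R^d$ set
\[
\ell(x,m,w):=\sup_{\xi\in\R^d}\{-w\cdot\xi-mH(x,\xi)\}.
\]
This function is convex, lower semicontinuous and one-homogeneous in $(m,w)$. For $m=0$ it is finite only if $w=0$. For $m>0$ it equals $mL(x,w/m)$, where $L$ is continuous, and
\begin{equation}\label{eq:ellgrowth}
\tfrac1C|w|^{r'}m^{1-r'}-Cm\le\ell(x,m,w)\le C|w|^{r'}m^{1-r'}+Cm .
\end{equation}
Let $\s K$ be the set of $(m,w)\in L^q(Q)\times L^1(Q;\R^d)$ with $m\ge0$ and
\begin{equation}\label{eq:CE}
\iint(m\,\partial_t\psi+w\cdot\nabla\psi)+\int m_0\psi(0)=0\qquad\text{for all }\psi\in C^1(\overline Q)\text{ with }\psi(T)=0.
\end{equation}
On $\s K$ the mass is conserved, and $\int\phi_T\dd m(T)=\int\phi_Tm_0+\iint w\cdot\nabla\phi_T$. Define
\[
\s B(m,w):=\iint\ell(x,m,w)+\int\phi_T\dd m(T),\qquad \s C(m):=\inf\{\s B(m,w):(m,w)\in\s K\},
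\]
with $\inf\emptyset=+\infty$. By \eqref{eq:ellgrowth} and H\"older's inequality, bounds on $\|m\|_{L^q}$ and $\iint\ell(x,m,w)$ give a bound on $\|w\|_{L^\kappa}$, where $\frac1\kappa=\frac1{r'}+\frac1{qr}<1$. Hence the infimum is attained when it is finite, and $\s C$ is convex, bounded below and weakly lower semicontinuous on $L^q(Q)$. The stationary flow $(m_0,0)$ shows that $\s C(m_0)<\infty$.

\begin{definition}
A pair $(m,h)\in L^q(Q)\times L^p(Q)$ is \emph{optimal} if
\begin{equation}\label{eq:optimal}
\s C(m)+\iint hm\le\s C(m')+\iint hm'\qquad\text{for all }m'\in L^q(Q).
\end{equation}
\end{definition}

We call $(m,w)\in\s K$ \emph{regular} if $m$ is continuous and positive on $\overline Q$, and $\partial_tm$ and $w$ are smooth on $\overline Q$.

\begin{lemma}\label{lem:regular}
If $\s C(m)<\infty$, there are regular $(m_j,w_j)\in\s K$, $j\ge1$, such that $m_j\to m$ in $L^q(Q)$ and $\limsup_j\s B(m_j,w_j)\le\s C(m)$.
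\end{lemma}

\begin{proof}
Let $w$ attain $\s C(m)$, and extend $(m,w)$ by $(m_0,0)$ for $t<0$. Let $(m_\e,w_\e)$ be its convolution with a mollifier $\rho_\e$ supported in $(0,\e)\times B_\e$. This is a smooth solution of the continuity equation on $\overline Q$, and $m_\e(0)\to m_0$ uniformly. We can therefore choose $\delta_\e\to0^+$ so that $R_\e:=m_0-(1-\delta_\e)m_\e(0)$ is positive. Note that $R_\e\to0$ uniformly.

The flow $\big((1-\delta_\e)m_\e+R_\e,(1-\delta_\e)w_\e\big)$ is regular and converges to $(m,w)$ in $L^q\times L^1$. In particular its terminal cost converges. By sublinearity and Jensen's inequality, the integral of $\ell$ along this flow is at most
\[
(1-\delta_\e)\int_{\R^{1+d}}\rho_\e(\tau,e)\int_{-\tau}^{T-\tau}\!\!\int\ell\big(x+e,m(t,x),w(t,x)\big)\dd x\dd t\dd\tau\dd e+o(1).
\]
This tends to $\iint\ell(x,m,w)$, by \eqref{eq:ellgrowth} and dominated convergence.
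\end{proof}

The next proposition adapts the duality arguments of \cite{Car,CarGra} to a cost that is merely measurable in $(t,x)$. We use the following minimax theorem \cite[Chapter 6]{AubEke}. Let $\s L$ be a real function on a product of two convex sets, the first of which lies in a reflexive Banach space. If $\s L$ is convex with weakly compact sublevel sets in the first variable, and affine in the second, then $\inf\sup\s L=\sup\inf\s L$.

\begin{proposition}\label{prop:duality}
If $(\phi,m)$ is a weak solution, then $(m,f(\cdot,m))$ is optimal. Conversely, if $(m,h)$ is optimal and $(x,m,h)\in\s Z$ a.e., then there is $\phi$ such that $(\phi,m)$ is a weak solution.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $h\in L^p(Q)$, and let $\phi\in BV(Q)$ satisfy
\begin{equation}\label{eq:sub}
\nabla\phi\in L^r(Q),\qquad-\partial_t\phi+H(x,\nabla\phi)\le h,\qquad\phi(T)\le\phi_T .
\end{equation}
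Let $(m',w')$ be regular. We integrate $m'$ against the nonnegative finite measure $\partial_t\phi+h-H(x,\nabla\phi)$ and then integrate by parts. This gives
\[
\int\phi(0)m_0\le\int\phi_Tm'(T)+\iint\big(-w'\cdot\nabla\phi-m'H(x,\nabla\phi)+hm'\big)\le\s B(m',w')+\iint hm'.
\]
By Lemma \ref{lem:regular},
\begin{equation}\label{eq:weakduality}
\int\phi(0)m_0\le\s C(m')+\iint hm'\qquad\text{for all }m'\in L^q(Q).
\end{equation}
Together with \eqref{eq:energy}, this proves the first assertion.

\emph{Step 2.} Now let $(m,h)$ be optimal, let $w$ attain $\s C(m)$, and set $V=\s C(m)+\iint hm$. Consider pairs $(m',w')\in L^q\times L^\kappa$ with $m'\ge0$ and $\iint\ell(x,m',w')<\infty$, and functions $\phi=\phi_T+\psi$ with $\psi$ as in \eqref{eq:CE}. Define
\[
\s L(m',w';\phi)=\iint\Big(\ell(x,m',w')+hm'+\tfrac1q|m'-m|^q+m'\partial_t\phi+w'\cdot\nabla\phi\Big)+\int\phi(0)m_0 .
\]
If $(m',w')\in\s K$, this equals $\s B(m',w')+\iint hm'+\frac1q\|m'-m\|_{L^q}^q$ for every $\phi$. Otherwise its supremum over $\phi$ is $+\infty$. Hence $\inf\sup\s L=V$. By \eqref{eq:ellgrowth} the minimax theorem applies, so there are $\phi_k$ with $\s L(\cdot,\cdot\,;\phi_k)\ge V-1/k$. Put
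\[
\alpha_k=-\partial_t\phi_k+H(x,\nabla\phi_k),\qquad G_k=\iint\big(\ell(x,m,w)+mH(x,\nabla\phi_k)+w\cdot\nabla\phi_k\big)\ge0 .
\]
The identity $\s L(m,w;\phi_k)=V$ reads
\begin{equation}\label{eq:V}
V=\int\phi_k(0)m_0+\iint(h-\alpha_k)m+G_k .
\end{equation}
Choosing $w'=-m'D_\xi H(x,\nabla\phi_k)$ in the lower bound for $\s L$, and using \eqref{eq:V}, we find
\[
G_k+\iint\Big((\alpha_k-h)(m'-m)-\tfrac1q|m'-m|^q\Big)\le\frac1k\qquad\text{for all }0\le m'\in L^q(Q).
\]
The choice $m'=m+(\alpha_k-h)_+^{p-1}$ shows that $G_k\to0$ and that $(\alpha_k-h)_+\to0$ in $L^p$. The choice $m'=(1-\delta)m$ gives $\limsup_k\iint(h-\alpha_k)m\le\delta^{q-1}\|m\|^q_{L^q}$ for every $\delta\in(0,1)$. By \eqref{eq:V},
\begin{equation}\label{eq:liminfV}
\liminf_k\int\phi_k(0)m_0\ge V .
\end{equation}

\emph{Step 3.} The functions $(\alpha_k)_+$ are bounded in $L^p$, and by \eqref{eq:liminfV}
\[
\iint m_0\big(H(x,\nabla\phi_k)+(\alpha_k)_-\big)=\int m_0\big(\phi_T-\phi_k(0)\big)+\iint m_0(\alpha_k)_+\le C .
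\]
Since $\min m_0>0$, it follows that $\nabla\phi_k$ is bounded in $L^r$ and $\partial_t\phi_k$ is bounded in $L^1$. Recall that $\phi_k(T)=\phi_T$. Along a subsequence, then, $\phi_k\to\phi\in BV(Q)$ in $L^1$ and $\nabla\phi_k\weakly\nabla\phi$ in $L^r$. By convexity of $H$, we have $-\partial_t\phi+H(x,\nabla\phi)\le h$.

Since $\partial_t\phi_k\ge-C-(\alpha_k)_+$, for every continuous $\eta\ge0$ and $0\le t_1<t_2\le T$,
\[
\int\eta\,\big(\phi_k(t_2)-\phi_k(t_1)\big)\ge-C\|\eta\|_\infty(t_2-t_1)^{1/q}.
\]
Taking $t_2=T$, and letting $k\to\infty$ and then $t_1\to T$, gives $\phi(T)\le\phi_T$. Taking $t_1=0$ and $\eta=m_0$ gives in the same way $\int\phi(0)m_0\ge V$. Thus \eqref{eq:sub} holds, and \eqref{eq:weakduality} shows that $\int\phi(0)m_0=V$.

Finally, the integrand of $G_k$ is nonnegative and convex in $\nabla\phi_k$. By lower semicontinuity, $\ell(x,m,w)+mH(x,\nabla\phi)+w\cdot\nabla\phi=0$ a.e., which means that $w=-mD_\xi H(x,\nabla\phi)$. Since $(x,m,h)\in\s Z$, we have $h\le f(x,m)$ and $hm=f(x,m)m$. All the conditions of Definition \ref{def:weak} follow.
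\end{proof}

\subsection{Localized oscillations}
The field $D\phi$ is a gradient, and $(m,w)$ is divergence free in space-time. Such pairs can oscillate in the directions of the cone
\[
\Lambda:=\{(P,W)\in\R^{1+d}\times\R^{1+d}:\ P\cdot W=0\}.
\]
Small balls and boxes in $Q$ are identified with subsets of $\R^{1+d}$.

\begin{lemma}\label{lem:wave}
Let $\zeta=(P,W)\in\Lambda$, and let $N$ be a unit vector with $N\cdot W=0$ and $P\in\R N$. Let $B\subset Q$ be a small open ball or box, let $A\in C_c^\infty(B)$, and let $\chi\in C^\infty(\R)$ be periodic with zero mean. Then there are $\psi_k\in C_c^\infty(B)$ and divergence free fields $\Xi_k\in C_c^\infty(B;\R^{1+d})$ such that, uniformly in $y$,
\[
(D\psi_k,\Xi_k)(y)=A(y)\chi(kN\cdot y)\,\zeta+O(1/k).
\]
\end{lemma}

\begin{proof}
Write $P=cN$, let $S$ be a periodic primitive of $\chi$, and put $u=k^{-1}A(y)S(kN\cdot y)$. Then take $\psi_k=cu$ and $\Xi_k=(N\cdot Du)W-(W\cdot Du)N$.
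\end{proof}

A vector $N$ as in the lemma exists for every $\zeta\in\Lambda$, because $1+d\ge2$.

We shall also use Baire's theorem in the following form. A pointwise limit of continuous maps from a complete metric space to a separable metric space is continuous at a residual set of points. Mollification is a compact operator, so we obtain the following principle \cite{Kir,DeLSze}.

\begin{lemma}\label{lem:baire}
Let $X$ be a complete metric space, let $1<q<\infty$, and let $\iota:X\to L^q(Q;\R^n)$ be continuous for the weak topology. Then $\iota$ is continuous for the strong topology of $L^1$ at a residual, and hence dense, set of points.
\end{lemma}

\section{A warm-up: bounded equilibria near a classical flow}\label{sec:warmup}

In this section we assume (H1)--(H3), and instead of (H4) we assume that
\begin{equation}\tag{H5}
H\in C^2(\T^d\times\R^d)\quad\text{and}\quad D^2_{\xi\xi}H\text{ is everywhere positive definite.}
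\end{equation}

\begin{definition}
A bounded open set $\Omega\subset\T^d\times(0,\infty)\times\R$ is \emph{admissible} if, for all $(x,h)$, every boundary point $m$ in $\R$ of the slice $\{m':(x,m',h)\in\Omega\}$ satisfies $(x,m,h)\in\s Z$.

A density $m$ is \emph{nowhere Sobolev} if $m\notin L^1(I;W^{\vartheta,1}(B))$ for every $\vartheta\in(0,1)$, every open interval $I\subset(0,T)$ and every ball $B\subset\T^d$.
\end{definition}

If $m$ is bounded and nowhere Sobolev, then so is every positive power of $m$, because $m$ is a H\"older function of that power.

\begin{proposition}\label{prop:h}
Let $\Omega$ be admissible. Let $(\bar\phi,\bar m)\in C^1(\overline Q)\times C(\overline Q)$ satisfy the last two lines of \eqref{eq:mfg}, and suppose that
\[
\big(x,\ \bar m,\ -\partial_t\bar\phi+H(x,\nabla\bar\phi)\big)\in\Omega\qquad\text{on }\overline Q .
\]
Then \eqref{eq:mfg} has a family of bounded weak solutions $(\phi,m)$ with uncountably many distinct densities. These densities are nowhere Sobolev, they satisfy $m(T)=\bar m(T)$, and $\bar m$ belongs to their weak-$*$ closure in $L^\infty(Q)$.
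\end{proposition}

\begin{proof}
A \emph{state} is a vector $z=(P,W)$ with $P=(a,\xi)$ and $W=(m,w)$ in $\R\times\R^d$. Fix $R>\|\nabla\bar\phi\|_\infty$ and set
\begin{align*}
\s M&=\{(x,z):\ w=-mD_\xi H(x,\xi),\ (x,m,-a+H(x,\xi))\in\Omega,\ |\xi|<R\},\\
\s E&=\{(x,z):\ w=-mD_\xi H(x,\xi),\ (x,m,-a+H(x,\xi))\in\s Z\}.
\end{align*}
The set $\s M$ is bounded and $\s E$ is closed. Let $\overline W=(\bar m,-\bar mD_\xi H(x,\nabla\bar\phi))$ and $\bar z=(D\bar\phi,\overline W)$. Then $(x,\bar z(y))\in\s M$ for all $y$, and our aim is to reach $\s E$.

\emph{Step 1. An open set containing $\s M$.} We say that $z_-$ and $z_+$ are \emph{connected at} $x$ if $(x,z_\pm)\in\s M$, $z_+-z_-\in\Lambda$, and
\begin{equation}\label{eq:connected}
m_+\ne m_-,\qquad\det\big(m_+D^2_{\xi\xi}H(x,\xi_+)-m_-D^2_{\xi\xi}H(x,\xi_-)\big)\ne0 .
\end{equation}
Let $\s U$ be the set of all points $(x,(1-\lambda)z_-+\lambda z_+)$ with $\lambda\in(0,1)$ and $z_\pm$ connected at $x$. This set is bounded. It contains $\s M$: if $(x,P,W)\in\s M$ and $\e>0$ is small, then the states $(P,(1\pm\e)W)$ are connected at $x$, by (H5).

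We claim that $\s U$ is open. Let $(x,z)\in\s U$ be given by $\lambda$ and $z_\pm$, and put $\mu=m_+-m_-$. For $(x',z')$ near $(x,z)$ and $\eta\in\R^d$, set
\[
m'_-=m'-\lambda\mu,\quad m'_+=m'+(1-\lambda)\mu,\quad \xi'_-=\xi'-\lambda\eta,\quad\xi'_+=\xi'+(1-\lambda)\eta,
\]
and $w'_\pm=-m'_\pm D_\xi H(x',\xi'_\pm)$. Consider the equation $(1-\lambda)w'_-+\lambda w'_+=w'$ for $\eta$. At $(x',z')=(x,z)$ it is solved by $\eta=\xi_+-\xi_-$. There, the derivative of its left-hand side in $\eta$ is $-\lambda(1-\lambda)$ times the matrix in \eqref{eq:connected}. The implicit function theorem gives a solution $\eta$ depending continuously on $(x',z')$. Since $\mu\ne0$, we can then determine $a'_\pm$ from
\[
(1-\lambda)a'_-+\lambda a'_+=a',\qquad (a'_+-a'_-)\mu+\eta\cdot(w'_+-w'_-)=0 .
\]
The states $z'_\pm$ are close to $z_\pm$, and they satisfy $z'_+-z'_-\in\Lambda$ and $z'=(1-\lambda)z'_-+\lambda z'_+$. The remaining conditions for being connected are open. Hence $(x',z')\in\s U$.

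\emph{Step 2. Approximate solutions.} Let $X_0$ be the set of fields $z=\bar z+(D\psi,\Xi)$ such that $\psi$ and $\Xi$ are smooth and compactly supported in $Q$, $\Xi$ is divergence free, and $(x,z(y))\in\s U$ for all $y\in Q$. It contains $\bar z$ and is bounded in $L^\infty$. Its weak-$*$ closure $X$ is therefore a compact metrizable space.

Let $\s V,\s V'\subset\s U$ be open. We say that a point $(x,z)$ \emph{splits into} $\s V'$ if there are $\zeta\in\Lambda$ and $s_-<0<s_+$ such that
\begin{equation}\label{eq:split}
(x,z+s\zeta)\in\s U\ \text{ for }s\in[s_-,s_+],\qquad(x,z+s_\pm\zeta)\in\s V'.
\end{equation}
Suppose that every point of $\s V$ splits into $\s V'$. We claim that for all $z\in X_0$ and $\e>0$ there is $z'\in X_0$, arbitrarily close to $z$ in $X$, with
\begin{equation}\label{eq:gain}
\big|\{y:(x,z'(y))\in\s V'\}\big|\ge\big|\{y:(x,z(y))\in\s V\}\big|-\e .
\end{equation}
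Indeed, take a point of the open set $O=\{y:(x,z(y))\in\s V\}$ and choose $\zeta$ and $s_\pm$ there. By continuity, \eqref{eq:split} holds for $(x,z(y))$, with the same $\zeta$ and $s_\pm$, on every sufficiently small closed ball around this point. By Vitali's theorem, finitely many disjoint such balls cover $O$ up to measure $\e/2$. In each ball we add the oscillation of Lemma \ref{lem:wave}. We take $0\le A\le1$, equal to $1$ on most of the ball. We take $\chi$ with values in $[s_-,s_+]$, equal to $s_-$ or $s_+$ on most of its period. For $k$ large, the resulting field lies in $X_0$, is close to $z$ in $X$, and satisfies \eqref{eq:gain}.

Now let $\s V_2$ be the set of points of $\s U$ at distance less than $\e$ from $\s E$. Let $\s V_1$ be the set of points that split into $\s V_2$. Both sets are open.

We check that $\s M\subset\s V_1$. Given $(x,P,W)\in\s M$, move in the direction $\zeta=(0,W)$. This changes the density, but neither $P$ nor the relation $w=-mD_\xi H(x,\xi)$. The state stays in $\s M$ until the density reaches the boundary of the slice of $\Omega$. At that moment it is in $\s E$, by admissibility. Stopping just before, on each side, gives \eqref{eq:split} with $\s V'=\s V_2$.

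Since $\s M\subset\s V_1$, every point of $\s U$ splits into $\s V_1$, by the definition of $\s U$. We apply \eqref{eq:gain} to the pair $(\s U,\s V_1)$ and then to the pair $(\s V_1,\s V_2)$. As $\e$ is arbitrary, every $z\in X$ is the limit of a sequence $z_k\in X_0$ with
\begin{equation}\label{eq:almost}
\iint\dist\big((x,z_k(y)),\s E\big)\to0 .
\end{equation}

\emph{Step 3. Exact solutions.} By Lemma \ref{lem:baire}, the inclusion $X\to L^1$ is strongly continuous at a residual set of points. By \eqref{eq:almost}, each such $z$ satisfies $(x,z(y))\in\s E$ a.e.

Being a limit of elements of $X_0$, the field $z$ has the form $(D\phi,W)$. Here $\phi$ is Lipschitz, $\phi=\bar\phi$ at $t=0$ and $t=T$, and for every Lipschitz function $\psi$
\[
\iint W\cdot D\psi=\iint\overline W\cdot D\psi=\int\bar m(T)\psi(T)-\int m_0\psi(0).
\]
This gives the continuity equation, with $m(T)=\bar m(T)$. Membership in $\s E$ gives $-\partial_t\phi+H(x,\nabla\phi)\le f(x,m)$ a.e., with equality where $m>0$. It follows that $W\cdot D\phi=-m(L(x,v)+f(x,m))$, so the choice $\psi=\phi$ gives \eqref{eq:energy}. Thus $(\phi,m)$ is a bounded weak solution.

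\emph{Step 4. Irregularity and multiplicity.} Fix $I$, $B$, $\vartheta$ and $M>0$. The set
\[
F=\{z\in X:\ \|m\|_{L^1(I;W^{\vartheta,1}(B))}\le M\}
\]
is closed in $X$. Let $z\in F\cap X_0$. Add to $z$ the oscillation of Lemma \ref{lem:wave} with $P=0$, $W=(1,0)$, $N=(0,e_1)$, $\chi=\cos$, and a small amplitude $A\not\equiv0$ supported in $I\times B$. Since $\s U$ is open, the resulting fields $z_k$ belong to $X_0$ for large $k$, and they converge to $z$ in $X$.

For all $t$ in some interval, $m_k(t)-m(t)$ converges to zero weakly in $L^1(B)$, while its norm stays away from zero. By Rellich's theorem, its $W^{\vartheta,1}(B)$ norm tends to infinity. By Fatou's lemma, $z_k\notin F$ for large $k$. Since $X_0$ is dense, $F$ has empty interior. A countable union of such sets $F$ contains every $z$ whose density fails to be nowhere Sobolev.

The solutions with nowhere Sobolev density therefore form a residual subset of $X$, and in particular they accumulate at $\bar z$. The same oscillation shows that the fields with any one prescribed density form a closed set with empty interior. By Baire's theorem, uncountably many densities occur.
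\end{proof}

\begin{theorem}\label{thm:focusing}
Assume (H1)--(H3), (H5) and $\phi_T\in C^2(\T^d)$. Suppose that $\inf_{m\ge0}f(x,m)=-\infty$ for every $x$. Then \eqref{eq:mfg} has uncountably many bounded weak solutions, with distinct and nowhere Sobolev densities.
\end{theorem}

\begin{proof}
Let $\bar m$ be the solution of the continuity equation with initial datum $m_0$ and with the $C^1$ velocity field $-D_\xi H(x,\nabla\phi_T)$. It is continuous and positive. Set $\bar\phi=\phi_T-c(T-t)$, so that
\[
\bar h:=-\partial_t\bar\phi+H(x,\nabla\bar\phi)=H(x,\nabla\phi_T)-c .
\]
Choose $c$ so large that $\bar h<\min_{0\le s\le\bar m}f(x,s)$ on $\overline Q$, and then choose $h_*<\min\bar h$. The set
\[
\Omega=\Big\{(x,m,h):\ m>0,\ \ h_*<h<\min_{0\le s\le m}f(x,s)\Big\}
\]
is open. It is bounded, by the assumption on $f$ and the compactness of $\T^d$. Each nonempty slice is an interval $(0,m_+)$ with $h<f(x,0)$ and $f(x,m_+)=h$. So $\Omega$ is admissible, and Proposition \ref{prop:h} applies.
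\end{proof}

\begin{theorem}\label{thm:necessity}
Assume (H2) and (H5), with $H$ and $f$ independent of $x$. Suppose that $f(m_1)>f(m_2)$ for some $0<m_1<m_2$. Then for $m_0\equiv m_1$, $\phi_T=0$ and every $T>0$, system \eqref{eq:mfg} has uncountably many bounded weak solutions, with distinct and nowhere Sobolev densities.
\end{theorem}

\begin{proof}
The set $\Omega=\{(x,m,h):0<m<m_2,\ f(m_2)<h<f(m)\}$ is bounded and open. A boundary point of a nonempty slice cannot be $m_2$. It is therefore either a root of $f(m)=h$, or the point $0$ with $f(0)\ge h$. So $\Omega$ is admissible. Choose $\bar h\in(f(m_2),f(m_1))$, and apply Proposition \ref{prop:h} to $\bar m\equiv m_1$ and $\bar\phi=(\bar h-H(0))(T-t)$.
\end{proof}

The data of Theorem \ref{thm:necessity} also admit a classical solution with constant density, so weak-strong uniqueness fails as well.

\begin{remark}\label{rem:noclassical}
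Theorem \ref{thm:focusing} is false for classical solutions. Let $d=1$, $H=\xi^2/2$ and $f=-m^2/2$. If $(\phi,m)\in C^2(\overline Q)\times C^1(\overline Q)$ is a solution, then $u_\pm=-\partial_x\phi\pm m$ solve Burgers' equation. Their characteristics do not cross, so $\partial_xu_\pm(0,\cdot)\ge-1/T$. By periodicity, the oscillation of $u_\pm(0,\cdot)$ is at most $1/T$. Hence there is no classical solution when $\max m_0-\min m_0>1/T$.
\end{remark}

\begin{remark}
Let $H=|\xi|^2/2$ and let $f$ be as in Theorem \ref{thm:focusing}. Let $\bar m$ be \emph{any} smooth positive function on $\overline Q$ with constant mass. Solve $\nabla\cdot(\bar m\nabla\varphi)=\partial_t\bar m$ with $\int\varphi=0$ at each time, and repeat the proof with $\bar\phi=\varphi-c(T-t)$. It follows that $\bar m$ is a weak-$*$ limit of solutions of the planning problem from $\bar m(0)$ to $\bar m(T)$. The mechanism, a fine mixture of crowds and empty space, is reminiscent of the Euler sprays of \cite{LiuPegSle}.
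\end{remark}

\section{Existence for general coercive couplings}\label{sec:main}

From now on we assume only (H1)--(H4). By Proposition \ref{prop:duality}, it suffices to find an optimal pair with values in $\s Z$.

\subsection{A family of monotone games}
The envelopes $f^\pm$ of \eqref{eq:envelopes} are continuous and nondecreasing in $m$. They satisfy $f^-\le f\le f^+$ and the same growth bounds as $f$. Let $b=f^+-f^-\ge0$ and $\theta(s)=(1+e^{-s})^{-1}$. For $\sigma\in\R$ define
\[
g_\sigma(x,m):=\big(1-\theta(m+\sigma)\big)f^-(x,m)+\theta(m+\sigma)f^+(x,m).
\]
The functions $g_\sigma$ satisfy the bounds in (H4) and are equicontinuous on bounded sets, uniformly in $\sigma$. If $m\le s\le m'$, then $f^\pm(x,m)\le f^\pm(x,s)\le f^\pm(x,m')$, and therefore
\begin{equation}\label{eq:gmono}
g_\sigma(x,m')-g_\sigma(x,m)\ge\big(\theta(m'+\sigma)-\theta(m+\sigma)\big)\max_{m\le s\le m'}b(x,s).
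\end{equation}
Thus $g_\sigma(x,\cdot)$ is nondecreasing, and it can be constant on an interval only if $b(x,\cdot)$ vanishes there. Oscillations of the density within such an interval are harmless. To disregard them, we measure densities through the Borel function
\[
\Psi(x,m):=\big|\{s\in(0,m):b(x,s)>0\}\big| .
\]
It is $1$-Lipschitz in $m$, and $0\le\Psi(x,m)\le m$. By \eqref{eq:gmono},
\begin{equation}\label{eq:equalitycase}
\big(g_\sigma(x,m')-g_\sigma(x,m)\big)(m'-m)=0\ \Longrightarrow\ g_\sigma(x,m')=g_\sigma(x,m)\ \text{ and }\ \Psi(x,m')=\Psi(x,m).
\end{equation}

\begin{definition}
A \emph{relaxed solution} is an optimal pair $(m,h)$ such that $h=g_\sigma(x,m)$ a.e., for some measurable function $\sigma:Q\to\R$.
\end{definition}

\begin{lemma}\label{lem:relaxed}
For every measurable $\sigma:Q\to\R$ there is a corresponding relaxed solution. All relaxed solutions satisfy $\|m\|_{L^q}+\|h\|_{L^p}\le C$ and $h\ge-C$, where $C$ depends only on the data.
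\end{lemma}

\begin{proof}
The functional
\[
m\mapsto\s C(m)+\iint\int_0^{m(y)}g_{\sigma(y)}(x,s)\dd s\dd y
\]
is proper, convex, lower semicontinuous and coercive on $\{m\in L^q(Q):m\ge0\}$. Let $m$ be a minimizer and $h=g_\sigma(x,m)$. Comparing $m$ with $m+\e(m'-m)$, using the convexity of $\s C$, and letting $\e\to0$ gives \eqref{eq:optimal}.

For any relaxed solution, \eqref{eq:optimal} with $m'=m_0$ and (H4) give $\iint m^q\le C+C\iint m^{q-1}$. The bounds follow.
\end{proof}

For a relaxed solution $(m,h)$ and $\mu>0$, set
\[
E_\mu(m,h):=\big\{y\in Q:\ m>2\mu,\ \ f^-(x,m+2\mu)<h<f^+(x,m-2\mu)\big\}.
\]
On this set there is room for an oscillation of size $\mu$. The next lemma says that outside it, the pair is almost in equilibrium.

\begin{lemma}\label{lem:near}
If $(m,h)$ is a relaxed solution, then $\dist((x,m,h),\s Z)\le2\mu$ a.e. outside $E_\mu(m,h)$.
\end{lemma}

\begin{proof}
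If $m=0$, then $h\le f^+(x,0)=f(x,0)$. If $b(x,m)=0$, then $h=f(x,m)$. In both cases $(x,m,h)\in\s Z$.

Otherwise $m$ belongs to the set $\{s>0:f^-(x,s)<h<f^+(x,s)\}$. This set is the interval $(m_-,m_+)$, where
\[
m_-=\inf\{s\ge0:f(x,s)>h\},\qquad m_+=\sup\{s\ge0:f(x,s)<h\}<\infty .
\]
We have $f(x,m_+)=h$ and $f(x,m_-)\ge h$, with equality if $m_->0$. Hence $(x,m_\pm,h)\in\s Z$. Finally, outside $E_\mu(m,h)$ the interval $[m-2\mu,m+2\mu]$ is not contained in $(m_-,m_+)$, so it contains $m_-$ or $m_+$.
\end{proof}

\subsection{Oscillation and correction}
We first show that any density of finite cost can be made to oscillate with no extra cost in the limit.

\begin{lemma}\label{lem:osc}
Let $\s C(m)<\infty$ and $\mu>0$, and let $E\subset\{m\ge2\mu\}$ be measurable. Then there are $\tilde m_j\ge0$ and measurable $\chi_j:Q\to[-1,1]$ such that $\chi_j\weakly0$ and $\chi_j^2\weakly\frac12$ weakly-$*$ in $L^\infty(Q)$, and
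\[
\|\tilde m_j-m-\mu\mathbf 1_E\chi_j\|_{L^q}\to0,\qquad\limsup_j\s C(\tilde m_j)\le\s C(m).
\]
\end{lemma}

\begin{proof}
Let $(m_j,w_j)$ be given by Lemma \ref{lem:regular}. Since $\mu\mathbf 1_E\le m/2$, the functions $a_j=\min\{\mu\mathbf 1_E,m_j/2\}$ converge to $\mu\mathbf 1_E$ in $L^q$.

Fix $j$. The velocity $v=w_j/m_j$ is continuous on $\overline Q$. Choose $\e>0$ so that
\[
|L(x,v')-L(x,v(y))|\le1/j\qquad\text{whenever }|v'-v(y)|\le2\e .
\]
Divide $Q$, up to a null set, into finitely many small open boxes, on each of which $|v-\bar v|\le\e$ for some constant vector $\bar v$. Choose a smooth function $A$, compactly supported in the union of the boxes, with $0\le A\le m_j/2$ and $\|A-a_j\|_{L^q}\le1/j$.

In each box we apply Lemma \ref{lem:wave} with $P=0$, $W=(1,\bar v)$ and $\chi=\cos$, and we add $\Xi_k$ to $(m_j,w_j)$. We obtain
\[
(\tilde m,\tilde w)=(m_j,w_j)+A\cos(kN\cdot y)\,(1,\bar v)+O(1/k),
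\]
where $N$ and $\bar v$ depend on the box. For large $k$ we have $\tilde m>0$ and $|\tilde w/\tilde m-v|\le2\e$. The added field is divergence free and compactly supported in $Q$. So $(\tilde m,\tilde w)\in\s K$ and the terminal cost is unchanged. Hence
\[
\s B(\tilde m,\tilde w)\le\s B(m_j,w_j)+\iint(\tilde m-m_j)L(x,v)+\frac Tj\int m_0 .
\]
As $k\to\infty$, the middle term tends to zero, $\cos(kN\cdot y)\weakly0$ and $\cos^2(kN\cdot y)\weakly\frac12$. It remains to take $\tilde m_j=\tilde m$ and $\chi_j=\cos(kN\cdot y)$, with $k=k(j)$ large enough.
\end{proof}

The next proposition is the key step. It turns these almost optimal densities into exact relaxed solutions that retain the oscillation.

\begin{proposition}\label{prop:perturb}
Let $(m,h)$ be a relaxed solution and let $\mu>0$. Then there are relaxed solutions $(m_j,h_j)$ such that $h_j\to h$ in $L^1(Q)$, $\Psi(\cdot,m_j)\weakly\Psi(\cdot,m)$ in $L^q(Q)$, and
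\[
\liminf_j\|\Psi(\cdot,m_j)-\Psi(\cdot,m)\|_{L^1}\ge\frac\mu2\,|E_\mu(m,h)| .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of the couplings.} Write $h=g_\sigma(x,m)$ and $E=E_\mu(m,h)$. Let $\tilde m_j$ and $\chi_j$ be given by Lemma \ref{lem:osc}, and set $\hat m_j=m+\mu\mathbf 1_E\chi_j$. Passing to a subsequence, we may assume that $\tilde m_j-\hat m_j\to0$ a.e., and that the $\tilde m_j$ are dominated by a fixed function in $L^q$.

At a point of $E$ we have $f^-(x,s)<h<f^+(x,s)$ for all $s\in[m-\mu,m+\mu]$. We can therefore define
\[
\sigma_j=\theta^{-1}\Big(\frac{h-f^-(x,\hat m_j)}{b(x,\hat m_j)}\Big)-\hat m_j\quad\text{on }E,\qquad\sigma_j=\sigma\quad\text{outside }E .
\]
These functions are measurable, and the sequence $(\sigma_j(y))_j$ is bounded for a.e. $y$. By construction,
\begin{equation}\label{eq:hat}
g_{\sigma_j}(x,\hat m_j)=h,\qquad\Psi(x,\hat m_j)=\Psi(x,m)+\mu\mathbf 1_E\chi_j\qquad\text{a.e. in }Q.
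\end{equation}
By equicontinuity of the $g_\sigma$ and dominated convergence,
\begin{equation}\label{eq:tildeh}
\tilde h_j:=g_{\sigma_j}(x,\tilde m_j)\to h\qquad\text{in }L^p(Q).
\end{equation}
Let $(m_j,h_j)$ be a relaxed solution corresponding to $\sigma_j$, as given by Lemma \ref{lem:relaxed}.

\emph{Step 2. The Lasry--Lions inequality.} The optimality of $(m_j,h_j)$ gives
\[
\s C(m_j)+\iint h_jm_j\le\s C(\tilde m_j)+\iint h_j\tilde m_j .
\]
Since $\tilde m_j\weakly m$ in $L^q$, Lemma \ref{lem:osc} and the optimality of $(m,h)$ give
\[
\s C(\tilde m_j)+\iint h\tilde m_j\le\s C(m)+\iint hm+o(1)\le\s C(m_j)+\iint hm_j+o(1).
\]
Adding these, we get $\iint(h_j-h)(m_j-\tilde m_j)\le o(1)$. By \eqref{eq:tildeh} and the bounds in $L^q$, we may replace $h$ by $\tilde h_j$:
\[
\iint\big(g_{\sigma_j}(x,m_j)-g_{\sigma_j}(x,\tilde m_j)\big)(m_j-\tilde m_j)\le o(1).
\]
The integrand is nonnegative, so along a subsequence it tends to zero a.e.

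\emph{Step 3. Conclusion.} Fix a point where this integrand tends to zero and where $\sigma_j$ and $\tilde m_j$ are bounded. By the lower bound in (H4), $m_j$ is bounded there too. Every limit point of $(\sigma_j,m_j,\tilde m_j)$ then satisfies the hypothesis of \eqref{eq:equalitycase}. Hence
\[
h_j-\tilde h_j\to0\qquad\text{and}\qquad\Psi(x,m_j)-\Psi(x,\tilde m_j)\to0\qquad\text{a.e.}
\]
These two sequences are bounded in $L^p$ and $L^q$ respectively, so they also tend to zero in $L^1$. With \eqref{eq:hat} and \eqref{eq:tildeh}, we obtain
\[
h_j\to h\qquad\text{and}\qquad\Psi(x,m_j)-\Psi(x,m)-\mu\mathbf 1_E\chi_j\to0\qquad\text{in }L^1(Q).
\]
Since $\chi_j\weakly0$ and $|\chi_j|\ge\chi_j^2\weakly\frac12$, the proposition follows.
\end{proof}

\subsection{Existence and multiplicity}

\begin{theorem}\label{thm:main}
Under (H1)--(H4), system \eqref{eq:mfg} has a weak solution.
\end{theorem}

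\begin{proof}
\emph{Step 1. A point of continuity.} Let $Y_0$ be the set of pairs $(\Psi(\cdot,m),h)$, where $(m,h)$ ranges over all relaxed solutions. By Lemma \ref{lem:relaxed}, $Y_0$ is a nonempty subset of $\mathbb B\times L^1(Q)$, for some closed ball $\mathbb B$ of $L^q(Q)$. We give $\mathbb B$ its weak topology, which is compact and metrizable, and $L^1(Q)$ its strong topology. The closure $Y$ of $Y_0$ is then a complete metric space.

By Lemma \ref{lem:baire}, the map $Y\ni(n,h)\mapsto n\in L^1(Q)$ is strongly continuous at a dense set of points. Fix such a point $(n,h)$. We shall construct a weak solution whose density satisfies $\Psi(\cdot,m)=n$.

Choose relaxed solutions $(m_k,h_k)$ such that $(n_k,h_k)\to(n,h)$ in $Y$, where $n_k=\Psi(\cdot,m_k)$. Then $n_k\to n$ and $h_k\to h$ in $L^1$. Along a subsequence, $h_k\to h$ a.e. and weakly in $L^p$, and $m_k\weakly m$ in $L^q$.

\emph{Step 2. The pair $(m,h)$ is optimal.} Since $h_k\ge-C$, for each $R>0$ the functions $\min\{h_k,R\}$ converge strongly in $L^p$. Hence $\liminf_k\iint h_km_k\ge\iint\min\{h,R\}\,m$. Letting $R\to\infty$ gives $\liminf_k\iint h_km_k\ge\iint hm$. Since $\s C$ is weakly lower semicontinuous, we can pass to the limit in \eqref{eq:optimal}.

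\emph{Step 3. The states approach $\s Z$.} Fix $\mu>0$. By Proposition \ref{prop:perturb}, there are $(n'_k,h'_k)\in Y_0$, at distance at most $1/k$ from $(n_k,h_k)$ in $Y$, such that
\[
\|n'_k-n_k\|_{L^1}\ge\frac\mu4\,|E_\mu(m_k,h_k)| .
\]
By the choice of $(n,h)$, both $n_k$ and $n'_k$ converge to $n$ in $L^1$. Thus $|E_\mu(m_k,h_k)|\to0$. Since $\mu$ is arbitrary, Lemma \ref{lem:near} shows that $\dist((x,m_k,h_k),\s Z)\to0$ in measure.

\emph{Step 4. The limit lies in $\s Z$.} Consider the bounded Carath\'eodory function
\[
\Theta(y,s)=\min\Big\{1,\ \dist\big((x,s,h(y)),\s Z\big)+|\Psi(x,s)-n(y)|\Big\},\qquad s\ge0 .
\]
By Step 3 and the strong convergence of $h_k$ and $n_k$, we have $\iint\Theta(y,m_k(y))\to0$. Along a subsequence, $(m_k)$ generates a Young measure $(\nu_y)$. Thus $\nu_y$ is a probability measure on $[0,\infty)$ with barycenter $m(y)$, and $\iint\Theta(y,m_k(y))\to\iint\langle\nu_y,\Theta(y,\cdot)\rangle$. For a.e. $y$, the measure $\nu_y$ is therefore concentrated on the closed set
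\[
S(y)=\{s\ge0:\ (x,s,h(y))\in\s Z,\ \ \Psi(x,s)=n(y)\}.
\]

This set is an interval. Indeed, let $s_1<s_2$ belong to it. Then $\Psi(x,\cdot)$ is constant on $[s_1,s_2]$, so the continuous function $b(x,\cdot)$ vanishes there. Hence $f(x,\cdot)=f^+(x,\cdot)$ is nondecreasing on $[s_1,s_2]$. For $s$ in this interval,
\[
h(y)\le f(x,s_1)\le f(x,s)\le f(x,s_2)=h(y),
\]
and so $s\in S(y)$.

It follows that the barycenter $m(y)$ belongs to $S(y)$. In other words, $(x,m,h)\in\s Z$ and $\Psi(x,m)=n$ a.e. By Step 2 and Proposition \ref{prop:duality}, $m$ is the density of a weak solution.
\end{proof}

Theorem \ref{thm:main} applies in particular to the nondecreasing coupling $\frac12(f^-+f^+)$. Its solutions tell us about the multiplicity of equilibria in the original game.

\begin{theorem}\label{thm:alternative}
Assume (H1)--(H4), and let $(\bar\phi,\bar m)$ be a weak solution for the coupling $\frac12(f^-+f^+)$.
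\begin{itemize}
\item[(i)] If $b(x,\bar m)=0$ a.e., then $(\bar\phi,\bar m)$ is a weak solution of \eqref{eq:mfg}, and every weak solution satisfies $f(x,m)=f(x,\bar m)$ a.e.
\item[(ii)] If the set $\{\bar m>0,\ b(x,\bar m)>0\}$ has positive measure, then \eqref{eq:mfg} has infinitely many weak solutions with distinct densities.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\bar h=\frac12(f^-+f^+)(x,\bar m)$. By Proposition \ref{prop:duality}, the pair $(\bar m,\bar h)$ is optimal. It is a relaxed solution, with $\sigma=-\bar m$.

(i) Here $\bar h=f(x,\bar m)=f^\pm(x,\bar m)$, so $(\bar\phi,\bar m)$ is a weak solution of \eqref{eq:mfg}. By the definition of the envelopes,
\[
\big(f(x,s)-f(x,\bar m)\big)(s-\bar m)\ge0\qquad\text{for all }s\ge0 .
\]
If $(\phi,m)$ is any weak solution, then $(m,f(\cdot,m))$ is optimal. Adding the two inequalities \eqref{eq:optimal} gives $\iint(f(x,m)-f(x,\bar m))(m-\bar m)\le0$. The integrand therefore vanishes, and $f(x,m)=f(x,\bar m)$ a.e.

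(ii) In this case $|E_\mu(\bar m,\bar h)|>0$ for some $\mu>0$. Proposition \ref{prop:perturb} gives a sequence in $Y_0$ whose first components converge weakly to $\Psi(\cdot,\bar m)$ but stay away from it in $L^1$. So the first component takes infinitely many values on $Y$. The same is then true on the dense set of points of continuity. By the proof of Theorem \ref{thm:main}, each of the latter values equals $\Psi(\cdot,m)$ for the density $m$ of some weak solution.
\end{proof}

\end{document}
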